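\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cm}{\mathrm{cm}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

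\title{The stable homotopy type of Hilbert schemes of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Lawson, the Chow varieties of $r$-cycles in $\PP^n$ converge to a product of Eilenberg--Mac~Lane spaces as the degree grows. We solve the corresponding problem for Hilbert schemes of subschemes of positive dimension. For $1\le r\le n-2$, the Hilbert schemes of $r$-dimensional subschemes of $\PP^n_\C$, stabilised by basic double links, have the homotopy type of
$$BU^{r+1}\times BU\langle 2\rangle\times BU\langle 4\rangle\times\cdots\times BU\langle 2(n-r)\rangle .$$
The same holds for their Cohen--Macaulay loci. The stable rational cohomology is freely generated by tautological classes. The proof uses a moving lemma for families of coherent sheaves, similar to that of Garkusha, Neshitov and Panin for framed correspondences. We also show that, on any smooth projective variety, families of subschemes are classified up to homotopy and stabilisation by a Grothendieck group of families of sheaves.
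\end{abstract}

\maketitle

\section{Introduction}

Chow varieties are reducible and singular, but Lawson~\cite{L} discovered that their topology becomes simple in the limit. Let $C_{r,d}(\PP^n)$ be the variety of effective $r$-cycles of degree $d$ in complex projective space, and increase $d$ by adding a fixed linear subspace. Then
\begin{equation}\label{eq:lawson}
\colim_d C_{r,d}(\PP^n)\simeq K(\Z,2)\times K(\Z,4)\times\cdots\times K(\Z,2(n-r)).
\end{equation}
This computation led to Lawson homology~\cite{F} and later to semi-topological $K$-theory~\cite{FW}.

Much less is known about Grothendieck's Hilbert schemes $\Hilb_P(\PP^n)$. Hartshorne~\cite{H1} proved that they are connected, and Horrocks~\cite{Ho} that they are simply connected. Gotzmann~\cite{Go} studied one-cycles on Hilbert schemes of space curves. For subschemes of dimension zero, Hoyois, Jelisiejew, Nardin, Totaro and Yakerson~\cite{HJNTY} found the homotopy type when the ambient dimension tends to infinity; see also~\cite{AGMMR}. For subschemes of positive dimension the counterpart of~\eqref{eq:lawson} has, to our knowledge, remained open, even for curves in $\PP^3$. We determine it here.

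The statement needs a way of increasing the Hilbert polynomial. Let $X$ be a smooth connected projective complex variety of dimension $n$ with a very ample line bundle $\OO(1)$. Fix $1\le r\le n-2$ and put $c=n-r$. For a polynomial $P$ of degree $r$, let $\cH_P$ denote either $\Hilb_P(X)$ or its open subset of Cohen--Macaulay subschemes of pure dimension $r$, with the analytic topology. The choice is made once and for all, and the results hold for both.

The union of $Z$ with a fixed subscheme does not depend continuously on $Z$. We use instead the basic double links of Lazarsfeld and Rao~\cite{LR}, in a form close to that of~\cite{KMMNP}. Suppose that $Z$ lies on a Cohen--Macaulay subscheme $Y$ of pure dimension $r+1$, and that a form $g$ vanishes on no component of $Y$. The \emph{basic double link} is the subscheme with ideal $gI_Z+I_Y$. It is obtained by attaching to $Z$ a hypersurface section of $Y$. Now let $Z$ lie on a complete intersection with equations $f_1,\dots,f_c$ of degrees $e,e+1,\dots,e+1$, and put $N=2e$. The $N$ successive links with $g=f_1$ and $I_Y=(f_2,\dots,f_c)^k$, $k=1,\dots,N$, produce the ideal
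\begin{equation}\label{eq:link}
f_1^N I_Z+(f_2,\dots,f_c)(f_1,\dots,f_c)^{N-1}.
\end{equation}
For large $e$ the equations can be chosen continuously in $Z$, and~\eqref{eq:link} gives a homotopy class of maps $\beta_e\colon\cH_P\to\cH_{P'}$ (Construction~\ref{con:beta}).

Start from any non-empty $\cH_{P_0}$, and let $\cH_\infty$ be the mapping telescope of
$$\cH_{P_0}\xrightarrow{\beta_{e_0}}\cH_{P_1}\xrightarrow{\beta_{e_1}}\cH_{P_2}\longrightarrow\cdots .$$
We say that a statement holds \emph{for rapidly growing sequences} if it holds whenever each $e_j$ exceeds a suitable bound depending on $e_0,\dots,e_{j-1}$.

For $X=\PP^n$, let $\eta$ be the hyperplane class. A flat family $M$ of sheaves over a base $A$ has \emph{tautological classes}
$$\kappa_{a,b}(M)=\int_{\PP^n}\ch_a(M)\,\eta^b\in H^{2(a+b-n)}(A;\Q).$$
On $\cH_{P_j}$ we take $M=\OO_\cZ(s_j)$, where $\cZ$ is the universal subscheme and $s_j=2(e_0^2+\dots+e_{j-1}^2)$. With this twist the classes of positive degree are compatible with the maps $\beta_{e_j}$. We write $BU\langle 2i\rangle$ for the $(2i-1)$-connected cover of $BU$.

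\begin{theorem}\label{th:main}
Let $X=\PP^n$, $1\le r\le n-2$ and $c=n-r$. For rapidly growing sequences there is a homotopy equivalence
$$\cH_\infty\simeq B:=BU^{r+1}\times BU\langle 2\rangle\times BU\langle 4\rangle\times\cdots\times BU\langle 2c\rangle .$$
Moreover, $H^*(\cH_\infty;\Q)$ is the polynomial algebra on the classes $\kappa_{a,b}$ with $a\ge c$, $0\le b\le n$ and $a+b>n$.
\end{theorem}

Thus each factor $K(\Z,2i)$ of~\eqref{eq:lawson} is replaced by $BU\langle 2i\rangle$, and $r+1$ further copies of $BU$ appear. For curves in $\PP^3$ the answer is $BU^3\times BSU$. Corollary~\ref{cor:finite} draws a consequence for individual Hilbert schemes.

Like~\eqref{eq:lawson}, the theorem describes a limit. We do not prove that the homotopy groups of $\cH_{P_j}$ are eventually constant. In particular we do not answer Hartshorne's question~\cite{H2} whether each Hilbert scheme of Cohen--Macaulay space curves is connected, although we determine all homotopy groups of the limit of these schemes. Families of space curves up to biliaison were studied earlier in~\cite{HMP}.

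Two obstacles separate Theorem~\ref{th:main} from~\eqref{eq:lawson}. Subschemes cannot be added, so there is no monoid to group-complete. Also, an induction on $r$ calls for a hyperplane section, whereas no hyperplane is transversal to all members of a typical family. We now outline how each is overcome.

For a finite CW complex $A$, let $G_r(X;A)$ be the Grothendieck group of homotopy classes of families over $A$ of sheaves with support of dimension at most $r$ (Section~\ref{sec:groups}). Let $G_r(X;A)_P$ be the set of classes with Hilbert polynomial $P$. The following theorem, proved in Appendix~\ref{app:lin}, removes the first obstacle.

\begin{theorem}[Linearisation]\label{th:lin}
Let $X$ be any smooth connected projective variety and let $1\le r\le n-2$. For rapidly growing sequences, passing to structure sheaves induces a bijection
$$[A,\cH_\infty]\longrightarrow G_r(X;A)_{P_0},$$
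natural in the finite CW complex $A$.
\end{theorem}

The groups $G_0$ are known by the work of Segal~\cite{S} and Walker~\cite{W}, recalled in Appendix~\ref{app:zero}. So Theorem~\ref{th:main} reduces to the next statement, where $K^0$ is complex topological $K$-theory.

\begin{theorem}\label{th:susp}
For $1\le r\le n-1$ there is a natural isomorphism
$$G_r(\PP^n;A)\cong K^0(A)\oplus G_{r-1}(\PP^{n-1};A).$$
\end{theorem}

To prove it we introduce the group $G_r^\tr(\PP^n;A)$ of \emph{transversal} families, those on whose fibres the last coordinate $x_n$ acts injectively. Theorem~\ref{th:susp} is the combination of the following two results, which hold for $1\le r\le n-1$.

\begin{theorem}\label{th:cone}
The Euler characteristic and the restriction to the hyperplane $x_n=0$ define an isomorphism
$$G^\tr_r(\PP^n;A)\longrightarrow K^0(A)\oplus G_{r-1}(\PP^{n-1};A).$$
\end{theorem}

\begin{theorem}\label{th:move}
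The natural map $G^\tr_r(\PP^n;A)\to G_r(\PP^n;A)$ is an isomorphism.
\end{theorem}

Theorem~\ref{th:move} resembles the moving lemma of Garkusha, Neshitov and Panin~\cite[Sections 6--7]{GNP}. They compare all framed correspondences with those that stay quasi-finite when the last equation $\varphi$ is omitted. They filter correspondences by a degree bound, and on the piece of degree less than $d$ they deform the other equations by $\varphi_i\mapsto\varphi_i-\tau\varphi^{d^i}$. For $\tau\ne0$ the result is quasi-finite because of the degree bound alone, and for $\tau=0$ it is so if the original correspondence was. One homotopy therefore proves both surjectivity and injectivity. We borrow their filtration by degree, and our argument has the same shape, with sheaves in place of correspondences and transversality in place of quasi-finiteness. Since our equations must stay homogeneous, we use the $e$-valued substitution $x_n\mapsto y$ given by $(x_n-y)^e+\tau h=0$.

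Several other devices are borrowed. Moving by a hypersurface in $\PP^{n+1}$, comparing two consecutive degrees, and degenerating to a cone come from Lawson~\cite{L} and Friedlander~\cite{F}. Families over a topological base are defined as in~\cite{FW}. Splitting exact sequences by a homotopy goes back to Grayson~\cite{Gr}. Turning a module into a square-zero thickening is suggested by~\cite{HJNTY}.

A \emph{variety} is a reduced separated scheme of finite type over $\C$, possibly reducible, and its points are closed points. The letter $A$ always denotes a finite CW complex, $I=[0,1]$, and $[-,-]$ denotes free homotopy classes. In Sections~\ref{sec:groups}--\ref{sec:move} we allow any $r$ with $0\le r<n$, and we require $r\ge1$ whenever transversality is mentioned.

\section{The groups $G_r(X;A)$ and $G^\tr_r(\PP^n;A)$}\label{sec:groups}

\begin{definition}
Let $U$ be an affine variety.
\begin{enumerate}
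\item $\cM_r(X;U)$ is the category of coherent sheaves $M$ on $X\times U$, flat over $U$, with $\dim\Supp M_u\le r$ for all $u\in U$.
\item $\cM_r^\cm(X;U)$ is the full subcategory in which each $M_u$ is zero or Cohen--Macaulay of pure dimension $r$.
\item For $X=\PP^n$ with coordinates $x_0,\dots,x_n$, the category $\cM_r^\tr(\PP^n;U)$ is the full subcategory of $\cM_r(\PP^n;U)$ in which $x_n\colon M_u(-1)\to M_u$ is injective for all $u$.
\item $\cM_r^{\tr,\cm}$ is the intersection of the last two categories.
\end{enumerate}
\end{definition}

Let $\cE(U)$ be any of these four categories. A short exact sequence with flat last term stays exact on fibres. Together with the depth lemma, this shows that $\cE(U)$ is closed under extensions and under kernels of surjections. It is also preserved by twists and by pull-backs in $U$.

\begin{definition}
A \emph{chart} on $A$ is a continuous map $A\to U(\C)$ to an affine variety. Equivalently, it is a homomorphism from $\C[U]$ to the ring $C(A)$ of continuous complex functions. A \emph{refinement} is a factorisation $A\to U'(\C)\to U(\C)$ through a morphism of affine varieties. Charts form a cofiltered category, and we put $\cE(A)=\colim\cE(U)$. Objects of $\cE(A)$ are called \emph{families over $A$}.
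\end{definition}

\begin{definition}
Let $\sim$ be the equivalence relation on families over $A$ generated by isomorphisms and by $M|_{A\times0}\sim M|_{A\times1}$ for $M\in\cE(A\times I)$. The equivalence classes form a commutative monoid under direct sum. Its Grothendieck group is denoted by $G^\cE(A)$. For the first three categories we write $G_r(X;A)$, $G_r^\cm(X;A)$ and $G_r^\tr(\PP^n;A)$.
\end{definition}

These are contravariant homotopy functors of $A$. An object of $\cE(U\times\A^1)$ gives, on any chart $A\to U(\C)$, a homotopy between its restrictions to $0$ and $1$. The coordinate on $\A^1$ is always called $\tau$. The twist $M\mapsto M(-1)$ induces an automorphism $t$ of $G^\cE(A)$. The Hilbert polynomial of a class is a locally constant function on $A$.

\begin{lemma}\label{l:ext}
If $0\to M'\to M\to M''\to0$ is exact in $\cE(U)$, then $M\sim M'\oplus M''$ on every chart $A\to U(\C)$. Consequently $G^\cE(A)$ is the cokernel of the difference of the two restriction maps $K_0\cE(A\times I)\to K_0\cE(A)$.
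\end{lemma}

\begin{proof}
Pull the sequence back to $U\times\A^1$ and push it out along $\tau\colon M'\to M'$. The resulting extension lies in $\cE(U\times\A^1)$. It restricts to $M$ at $\tau=1$ and splits at $\tau=0$. Hence the two groups have the same generators and equivalent relations.
\end{proof}

\begin{construction}\label{con:jou}
Let $Y$ be a quasi-projective variety, and let $M$ be a coherent sheaf on $X\times Y$, flat over $Y$, whose fibres satisfy the conditions defining $\cE$. By Jouanolou~\cite{J} there is a torsor $\widetilde Y\to Y$ under a vector bundle with $\widetilde Y$ affine. A continuous map $A\to Y(\C)$ lifts to $\widetilde Y(\C)$, uniquely up to homotopy, and the lift is a chart. So $M$ defines a natural map
$$[A,Y(\C)]\longrightarrow\cE(A)/{\sim}.$$
If $A\to Y(\C)$ factors through a chart $U$ and a morphism $U\to Y$, its image is the class of the pull-back of $M$ to $U$. One sees this on the common refinement $U\times_Y\widetilde Y$.
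\end{construction}

In particular, a map $Z\colon A\to\cH_P$ has a structure sheaf $\OO_Z$, well defined up to $\sim$. Every object of $\cM_r(X;U)$ is pulled back from a finite union of Quot schemes of some $\OO(-m)^k$. Since complex varieties have finite homotopy type, it follows that $G_r(X;A)$ is countable. Finally, every such object has a finite locally free resolution. It therefore has a Chern character in $H^*(X\times A;\Q)$, which depends additively on its class in $G_r(X;A)$.

\section{Geometric lemmas}\label{sec:geom}

We use two elementary facts. First, if $Y\subset X$ is an irreducible closed subvariety of positive dimension, then
\begin{equation}\label{eq:rank}
\operatorname{rank}\bigl(H^0(X,\OO(k))\to H^0(Y,\OO(k))\bigr)\ge k+1\qquad(k\ge0).
\end{equation}
Indeed, take the monomials in two linear forms whose ratio is not constant on $Y$. The second fact is a dimension count.

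\begin{lemma}\label{l:gen}
Let $U'$ be a variety, $V$ a finite-dimensional vector space and $\Sigma\subset U'\times V$ a constructible set. If every fibre of $\Sigma\to U'$ has codimension greater than $\dim U'$ in $V$, then $U'\times\{v\}$ misses $\Sigma$ for general $v\in V$.
\end{lemma}

\begin{proof}
We have $\dim\Sigma<\dim V$, so the projection of $\Sigma$ to $V$ is not dense.
\end{proof}

\begin{definition}
An \emph{$e$-sequence} for $M\in\cM_r(X;U)$ is a tuple $f=(f_1,\dots,f_c)$ of sections of $\OO(e),\OO(e+1),\dots,\OO(e+1)$ on $X\times U$ with two properties: each $f_i$ annihilates $M$, and the zero scheme $W$ of $f$ has fibres of dimension $r$ over $U$.
\end{definition}

Such an $f$ is a regular sequence along $W$ on each fibre. Hence it is a regular sequence along $W$ on $X\times U$, and $\OO_W\in\cM_r^\cm(X;U)$.

\begin{lemma}\label{l:seq}
Let $M\in\cM_r(X;U)$. For all sufficiently large $e$ the following hold.
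\begin{enumerate}
\item There is an $e$-sequence for $M$.
\item Any two $e$-sequences for $M$ are the restrictions to $\tau=0,1$ of an $e$-sequence for the pull-back of $M$ to $U\times\A^1$.
\item If $M$ is transversal, the sequence in $(1)$ can be chosen so that $\OO_W$ is transversal.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak b$ be the annihilator of $M$. Choose $m$ such that $\mathfrak b(m)$ is generated by global sections $b_1,\dots,b_s$. Their common zero set on $X\times\{u\}$ is $\Supp M_u$. Assume $e>m+\dim U$.

(1) Suppose that $f_1,\dots,f_{i-1}$ have been chosen, where $i\le c$, and that their zero scheme has fibres of dimension $n-i+1$. Let $e'\in\{e,e+1\}$ be the required degree of $f_i$. We look for $f_i$ in the form $v\cdot b=\sum v_lb_l$ with $v\in V=H^0(X,\OO(e'-m))^s$.

A component $Y$ of the fibre over $u$ has dimension $n-i+1>r$, so some $b_l$ is non-zero on $Y$. By~\eqref{eq:rank}, the linear map $v\mapsto(v\cdot b)|_Y$ has rank at least $e-m+1$. Hence, for any form $a$ of degree $e'$, those $v$ for which $a+v\cdot b$ vanishes on some component of the fibre form a set of codimension at least $e-m+1>\dim U+1$. This condition is a condition on fibre dimension, so it is constructible. Lemma~\ref{l:gen} with $a=0$ provides $f_i$.

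(2) Given $f$ and $f'$, put $f_i^\tau=(1-\tau)f_i+\tau f_i'+\tau(1-\tau)\,v\cdot b$. Choose $v$ successively for $i=1,\dots,c$ by the same argument, over the base $U\times(\A^1-\{0,1\})$.

(3) In step $i$, require in addition that $f_i$ vanish on no component of the intersection of the previous fibre with the hyperplane $x_n=0$. These components have dimension $n-i\ge r\ge1$. They do not lie in $\Supp M_u$, which meets the hyperplane in dimension less than $r$. So the same estimate applies. In the end each $W_u$ is Cohen--Macaulay and meets the hyperplane properly, and thus $x_n$ acts injectively on $\OO_{W_u}$.
\end{proof}

\begin{lemma}\label{l:surj}
Let $M\in\cM_r(X;U)$. There are integers $m$ and $k$ with the following property. If a finite list of integers $(j_\alpha)$ has at least $k$ entries that are $\ge m$, then there is a surjection $\bigoplus_\alpha\OO(-j_\alpha)\to M$. Moreover, any two such surjections are the restrictions to $\tau=0,1$ of a surjection over $U\times\A^1$.
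\end{lemma}

\begin{proof}
Choose $m$ such that $M(m)$ is generated by $\mu$ global sections, and put $k=\mu+n+\dim U+1$. For $j\ge m$, the products of these sections with forms of degree $j-m$ span a finite-dimensional space $V_j$ which generates $M(j)$. Let $V$ be the direct sum of the spaces $V_{j_\alpha}$ over all $\alpha$ with $j_\alpha\ge m$. Its elements are homomorphisms $\psi\colon\bigoplus\OO(-j_\alpha)\to M$.

At a point $z\in X\times U$ the fibre of $M$ has dimension at most $\mu$, and $\psi$ prescribes at least $k$ arbitrary vectors in it. So, for any fixed homomorphism $a$, those $\psi$ for which $a+\psi$ is not surjective at $z$ form a set of codimension at least $k-\mu+1>n+\dim U+1$. Lemma~\ref{l:gen} over $X\times U$, with $a=0$, gives a surjection. Given surjections $\phi$ and $\phi'$, the same lemma over $X\times U\times(\A^1-\{0,1\})$ shows that $(1-\tau)\phi+\tau\phi'+\tau(1-\tau)\psi$ is surjective for general $\psi$.
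\end{proof}

\begin{lemma}\label{l:res}
The inclusions $\cM_r^\cm\subset\cM_r$ and $\cM_r^{\tr,\cm}\subset\cM_r^\tr$ induce isomorphisms on the groups $G^\cE(A)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:seq}, every $M\in\cM_r(X;U)$ is a quotient of some $\OO_W(-m)^k\in\cM_r^\cm(X;U)$. If $M$ is transversal, this sheaf and the kernel can be taken transversal too. Suppose that the fibres of $M$ have depth at least $\delta$ at all points. Then those of the kernel have depth at least $\min(r,\delta+1)$. After $r$ steps we obtain a finite resolution of $M$ by objects of the smaller category.

Both categories are closed under extensions and kernels of surjections. By the resolution theorem~\cite[II.7.6]{We}, the inclusion induces an isomorphism on $K_0$ for every $U$. Now pass to the colimit over the charts on $A$ and on $A\times I$, and apply Lemma~\ref{l:ext}.
\end{proof}

\section{The group $G^\tr_r(\PP^n;A)$}\label{sec:cone}

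Identify $\PP^{n-1}$ with the hyperplane $x_n=0$, and let $o=(0:\dots:0:1)$. We have three natural homomorphisms
$$K^0(A)\xrightarrow{\ \epsilon\ }G_r^\tr(\PP^n;A)\xrightarrow{\ \rho\ }G_{r-1}(\PP^{n-1};A),\qquad \chi\colon G_r^\tr(\PP^n;A)\to K^0(A).$$
The map $\epsilon$ sends a vector bundle $E$ to $E\otimes\OO_o$. Here we use Swan's isomorphism $K^0(A)=K_0(C(A))=\colim K_0(\C[U])$. The map $\rho$ is restriction to $\PP^{n-1}$. It preserves flatness because $x_n$ is injective on fibres. The map $\chi$ takes the class of the derived direct image on the chart. Clearly $\chi\epsilon=\mathrm{id}$ and $\rho\epsilon=0$.

\begin{construction}
Let $R=\C[U]$. Let $\Lambda$ be a finitely generated graded $R[x_0,\dots,x_{n-1}]$-module whose graded pieces are projective over $R$, and whose associated sheaf lies in $\cM_{r-1}(\PP^{n-1};U)$. Denote by $\Cone\Lambda$ the sheaf on $\PP^n\times U$ associated with $\Lambda[x_n]$.

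This sheaf lies in $\cM_r^\tr(\PP^n;U)$, and its restriction to $\PP^{n-1}$ is the sheaf associated with $\Lambda$. The construction is exact and commutes with base change. If $\Lambda$ is concentrated in one degree, then $\Cone\Lambda\cong\Lambda\otimes\OO_o$.
\end{construction}

For a family $L$ write $\Gamma_{\ge m}L=\bigoplus_{j\ge m}H^0(L(j))$. When $m$ is large, this module is finitely generated, its graded pieces are projective over $R$, and it commutes with base change.

\begin{proof}[Proof of Theorem~\ref{th:cone}]
Let $\overline G$ be the cokernel of $\epsilon$. Since $\chi$ splits $\epsilon$, it suffices to show that $\rho\colon\overline G\to G_{r-1}(\PP^{n-1};A)$ is bijective.

For $L\in\cM_{r-1}(\PP^{n-1};U)$ let $\gamma(L)$ be the class of $\Cone\Gamma_{\ge m}L$ in $\overline G$, with $m$ large. It does not depend on $m$, because $\Gamma_{\ge m}L/\Gamma_{\ge m+1}L$ is concentrated in one degree. It is additive. It respects $\sim$, because the construction can be made on a chart of $A\times I$. So $\gamma$ is a homomorphism, and $\rho\gamma=\mathrm{id}$.

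It remains to prove that $\gamma\rho=\mathrm{id}$. Let $M\in\cM_r^\tr(\PP^n;U)$, take $m$ large, and put $\Gamma=\Gamma_{\ge m}M$ and $\Lambda=\Gamma/x_n\Gamma$. The element $x_n$ is injective on $\Gamma$, and there is an exact sequence
\begin{equation}\label{eq:lambda}
0\to\Gamma_{\ge m+1}(\rho M)\to\Lambda\to H^0(M(m))\to0,
\end{equation}
whose last term sits in degree $m$. In particular $\Lambda$ is projective over $R$. A graded $R$-linear section of $\Gamma\to\Lambda$ therefore gives an isomorphism of $R[x_n]$-modules $\Gamma\cong\Lambda\otimes_RR[x_n]$.

Let $\widetilde\Gamma$ be the extension of scalars of $\Gamma$ along
$$R[x_0,\dots,x_n]\to R[\tau][x_0,\dots,x_n],\qquad x_n\mapsto\tau x_n,\quad x_i\mapsto x_i\ \ (i<n).$$
As an $R[\tau][x_n]$-module it is $\Lambda\otimes_RR[\tau][x_n]$. So it is flat over $R[\tau]$, it has the same Hilbert function as $\Gamma$, and $x_n$ is injective on its fibres. Its sheaf thus lies in $\cM_r^\tr(\PP^n;U\times\A^1)$. This sheaf restricts to $M$ at $\tau=1$ and to $\Cone\Lambda$ at $\tau=0$. By~\eqref{eq:lambda} and Lemma~\ref{l:ext}, $[M]=\gamma(\rho M)$ in $\overline G$.
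\end{proof}

\section{A filtration on $\cM_r^\cm(\PP^n;U)$}\label{sec:filt}

\begin{definition}
A family $M\in\cM_r^\cm(\PP^n;U)$ is \emph{$d$-bounded} if, for every $u\in U$, all irreducible components of $\Supp M_u$ have degree at most $d$.
\end{definition}

This condition is preserved by pull-backs and direct sums. The Hilbert polynomial of $M_u$ takes finitely many values on $U$, so every family is $d$-bounded for some $d$. The next lemma plays the role of~\cite[Lemma 7.1]{GNP}. It provides a single deformation that works for all $d$-bounded families.

\begin{lemma}\label{l:form}
Let $r\ge1$ and $d\ge1$. For every sufficiently large $e$ there is a form $h$ of degree $e$ in $x_0,\dots,x_n$, not containing the monomial $x_n^e$, with the following property. For every $\tau\ne0$, the form $x_n^e+\tau h$ vanishes on no irreducible subvariety of $\PP^n$ of dimension $r$ and degree at most $d$.
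\end{lemma}

\begin{proof}
These subvarieties are parametrised by a variety $T$, which is open in a finite union of Chow varieties. Let $V$ be the space of forms of degree $e$ without the monomial $x_n^e$. For $Y\in T$, the restriction map from $V$ to $H^0(Y,\OO(e))$ has rank at least $e$, by~\eqref{eq:rank}. So for fixed $Y$ and $\tau\ne0$, the forms $h\in V$ with $(x_n^e+\tau h)|_Y=0$ make up a set of codimension at least $e$. For $e>\dim T+1$, apply Lemma~\ref{l:gen} over $T\times(\A^1-0)$.
\end{proof}

\section{Moving lemma}\label{sec:move}

Fix $d$, and take $e$ and $h$ as in Lemma~\ref{l:form}. Give $\PP^{n+1}$ the coordinates $x_0,\dots,x_n,y$, and let $D\subset\PP^{n+1}\times\A^1$ be the hypersurface
$$(x_n-y)^e+\tau h(x_0,\dots,x_n)=0 .$$
Up to sign, this equation is monic of degree $e$ both in $y$ and in $x_n$. Hence the two projections
$$p=(x_0:\dots:x_{n-1}:x_n),\qquad q=(x_0:\dots:x_{n-1}:y)$$
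define finite flat morphisms $D\to\PP^n\times\A^1$. The formula $\Psi(M)=q_*p^*M$ defines an exact functor
$$\Psi\colon\cM_r(\PP^n;U)\to\cM_r(\PP^n;U\times\A^1),$$
which commutes with base change. We write $\Psi_0$ and $\Psi_1$ for its restrictions to $\tau=0$ and $\tau=1$.

\begin{lemma}\label{l:move}
Let $M\in\cM_r^\cm(\PP^n;U)$ be $d$-bounded.
\begin{enumerate}
\item $\Psi_0(M)$ has a filtration with quotients $M,M(-1),\dots,M(-e+1)$.
\item $\Psi_1(M)$ is transversal.
\item If $M$ is transversal, then $\Psi(M)$ is transversal over all of $U\times\A^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibre $D_0$ is a thickening of the hyperplane $y=x_n$. On this hyperplane $p$ and $q$ coincide and are isomorphisms. Filtering by powers of $x_n-y$ gives (1).

Fix a point $(u,\tau)$. The last coordinate of $\PP^n$ pulls back under $q$ to $y$. So for (2) and (3) we must check that $y$ is injective on the sheaf $p^*M_u$ on $D_\tau$. On $D_\tau$ the form $g_\tau=x_n^e+\tau h$ is a multiple of $y$. Since $p$ is flat, it is enough that $g_\tau$ be injective on $M_u$.

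The associated points of $M_u$ are generic points of subvarieties of dimension $r$ and degree at most $d$. So for $\tau\ne0$ injectivity follows from Lemma~\ref{l:form}. For $\tau=0$ we have $g_0=x_n^e$, which is injective on $M_u$ when $M$ is transversal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:move}]
Denote the map by $\iota$. It commutes with the automorphism $t$. Put $[e]=1+t+\dots+t^{e-1}$, so that $[e+1]-[e]=t^e$.

\emph{Surjectivity.} By Lemma~\ref{l:res}, $G_r(\PP^n;A)$ is generated by classes of Cohen--Macaulay families $M$. Choose $d$ such that $M$ is $d$-bounded. For every large $e$, parts (1) and (2) of Lemma~\ref{l:move} show that
$$[e]\cdot[M]=[\Psi_0M]=[\Psi_1M]$$
lies in the image of $\iota$. Hence so does $t^e[M]$, and therefore so does $[M]$.

\emph{Injectivity.} Let $\iota(\xi)=0$. By Lemma~\ref{l:res} we can write $\xi=[M]-[M']$ with $M,M'\in\cM_r^{\tr,\cm}(A)$. By the same lemma, $[M]=[M']$ in $G_r^\cm(\PP^n;A)$. So there is a Cohen--Macaulay family $L$ such that $M\oplus L$ and $M'\oplus L$ are joined by a finite chain of isomorphisms and Cohen--Macaulay homotopies.

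Choose $d$ such that all the families in this chain, as well as $M$, $M'$ and $L$, are $d$-bounded. Let $e$ be large. By Lemma~\ref{l:move}(2), the functor $\Psi_1$ turns the chain into a chain of transversal families. Thus $[\Psi_1M]=[\Psi_1M']$ in $G_r^\tr(\PP^n;A)$. By parts (1) and (3), in this same group
$$[\Psi_1M]=[e]\cdot[M],\qquad[\Psi_1M']=[e]\cdot[M'].$$
So $[e]\xi=0$ for all large $e$. Then $t^e\xi=0$, and hence $\xi=0$.
\end{proof}

Theorems~\ref{th:cone} and~\ref{th:move} together give Theorem~\ref{th:susp}.

\section{Proof of Theorem~\ref{th:main}}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Theorem~\ref{th:susp} $r$ times, and then Proposition~\ref{p:zero}. We obtain natural isomorphisms of groups
$$G_r(\PP^n;A)\cong K^0(A)^r\oplus G_0(\PP^c;A)\cong[A,\Z^{r+1}\times B].$$
In particular $G_r(\PP^n;\mathrm{pt})\cong\Z^{r+1}$. The Hilbert polynomial is injective on this group, since linear subspaces of dimensions $0,\dots,r$ have linearly independent Hilbert polynomials. Hence $G_r(\PP^n;A)_0\cong[A,B]$. Subtracting a constant class identifies $G_r(\PP^n;A)_{P_0}$ with this group. Theorem~\ref{th:lin} now gives a natural bijection
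\begin{equation}\label{eq:bij}
[A,\cH_\infty]\cong[A,B].
\end{equation}

Each $\cH_{P_j}$ has finite homotopy type, so~\eqref{eq:bij} assigns to it a map $\lambda_j\colon\cH_{P_j}\to B$. By naturality $\lambda_{j+1}\beta_{e_j}\simeq\lambda_j$. These maps extend to a map $\lambda\colon\cH_\infty\to B$ on the telescope, which induces~\eqref{eq:bij}. The space $B$ is connected and simply connected. Taking $A$ to be a point and then a circle shows that $\cH_\infty$ is so too. Taking $A$ to be a sphere then shows that $\lambda$ is bijective on all homotopy groups. Both spaces have the homotopy type of CW complexes, so $\lambda$ is a homotopy equivalence.

We turn to cohomology. For $a+b=n+i$ with $i>0$, the class $\kappa_{a,b}$ is an additive natural transformation $G_r(\PP^n;A)\to H^{2i}(A;\Q)$ which vanishes on constant families. It therefore defines a primitive class in $H^{2i}(B;\Q)$. By~\eqref{eq:formula} below, this class pulls back under $\lambda_j$ to $\kappa_{a,b}(\OO_\cZ(s_j))$.

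The algebra $H^*(B;\Q)$ is polynomial on its primitive elements. These lie in even degrees, and in degree $2i$ they form a space of dimension $r+1+\min(i,c)$. This is also the number of pairs $(a,b)$ with $a+b=n+i$, $a\ge c$ and $0\le b\le n$. So we need only show that the corresponding classes $\kappa_{a,b}$ are linearly independent.

For each such pair we exhibit a class $\xi$ with $\ch_{a'}\xi=0$ for $a'<a$ and $\kappa_{a,b}(\xi)\ne0$. This suffices: given a non-trivial linear relation, evaluate it on the class $\xi$ belonging to the largest $a$ that occurs.

If $a\le n$, let $A$ be the Grassmannian of linear subspaces of codimension $a$ in $\PP^n$, with universal quotient bundle $E$ of rank $a$. Let $\xi$ be the structure sheaf of the universal subspace. Its fibres have dimension $n-a\le r$. By the Koszul resolution, its Chern character begins with $c_a(E\boxtimes\OO(1))$. Hence $\kappa_{a,b}(\xi)=c_i(E)$, which is non-zero because $i\le a$.

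If $a>n$, let $A=\PP^n\times\PP^{a-n}$. Let $\Delta\subset\PP^n\times A$ be the graph of the first projection, and let $L$ be the hyperplane bundle of $\PP^{a-n}$. Take $\xi=\OO_\Delta\otimes(L-1)^{a-n}$. Its Chern character begins with $[\Delta]\,c_1(L)^{a-n}$. Hence $\kappa_{a,b}(\xi)=\eta^bc_1(L)^{a-n}\ne0$.
\end{proof}

\begin{corollary}\label{cor:finite}
In the situation of Theorem~\ref{th:main}, fix $k$. For all large $j$ the map
$$\lambda_j^*\colon H^i(B;\Z)\to H^i(\cH_{P_j};\Z)$$
is split injective for $i\le k$. In particular, the classes $\kappa_{a,b}$ of that theorem satisfy no polynomial relation of degree at most $k$ on $\cH_{P_j}$.
\end{corollary}

\begin{proof}
Choose a CW structure of finite type on $B$. By~\eqref{eq:bij}, the inclusion of the $(k+1)$-skeleton factors through $\lambda_j$ up to homotopy, for all large $j$. This inclusion induces isomorphisms on $H^i$ for $i\le k$.
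\end{proof}

\appendix

\section{}\label{app:zero}

This appendix identifies the groups $G_0$. For a variety $Y$, let $Q_d^k(Y)$ be the variety of quotients $\OO_Y^k\to M$ of length $d$ for which $\C^k\to H^0(M)$ is surjective. Put
$$\cQ(Y)=\coprod_{d\ge0}\colim_k Q^k_d(Y)(\C).$$
Direct sum makes $\cQ(Y)$ an $E_\infty$-space. Let $ku$ be the connective complex $K$-theory spectrum. The following result is the algebraic form of Segal's model for $K$-homology~\cite{S}.

\begin{theorem}[Walker~\cite{W}]\label{th:walker}
For a smooth quasi-projective complex variety $Y$, the group completion of $\cQ(Y)$ is equivalent, as an infinite loop space, to $\Omega^\infty(ku\wedge Y(\C)_+)$.
\end{theorem}

\begin{proposition}\label{p:zero}
There is a natural isomorphism of groups
$$G_0(\PP^c;A)\cong[A,\ \Z\times BU\times BU\langle2\rangle\times\cdots\times BU\langle2c\rangle].$$
\end{proposition}

\begin{proof}
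Put $Y=\PP^c$. Construction~\ref{con:jou} gives a homomorphism of monoids from $[A,\cQ(Y)]$ to $\cM_0(Y;A)/{\sim}$. We construct its inverse. For $M\in\cM_0(Y;U)$, the module $H^0(M)$ is finitely generated and projective over $\C[U]$. A tuple $s$ of generators defines a map $U(\C)\to\cQ(Y)$. Two tuples $s$ and $s'$ give homotopic maps: pass linearly from $(s,0)$ to $(s,s')$ to $(0,s')$, and then to $(s',0)$ along a path in a general linear group. Applied to charts on $A$ and on $A\times I$, this defines the inverse.

By Lemma~\ref{l:ext}, the monoid $\pi_0\cQ(Y)$ is $\mathbb N$, generated by the structure sheaf $x$ of a point. The cyclic permutation of $x\oplus x\oplus x$ is a null-homotopic loop, because $GL_3(\C)$ is connected. Under this condition the telescope of addition of $x$ is the localisation of the $E_\infty$-space at $x$~\cite[Proposition 5.1]{BEHKSY}. Here that localisation is the group completion.

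It follows that the group of homotopy classes of maps from $A$ to the group completion is obtained from the monoid $[A,\cQ(Y)]$ by inverting $x$. So it is the Grothendieck group $G_0(Y;A)$. Finally, apply Theorem~\ref{th:walker} and the splitting $ku\wedge\PP^c_+\simeq\bigvee_{i=0}^c\Sigma^{2i}ku$.
\end{proof}

\section{}\label{app:lin}

Here we construct the maps $\beta_e$ and prove Theorem~\ref{th:lin}. Let $\cE$ be $\cM_r$ if $\cH_P$ is the whole Hilbert scheme, and $\cM_r^\cm$ if it is the Cohen--Macaulay locus. By Lemma~\ref{l:res}, in both cases $G^\cE(A)=G_r(X;A)$. Let $\cH$ be the disjoint union of the spaces $\cH_P$. We keep the notation $N=2e$.

For a multi-index $\alpha\in\mathbb N^c$ put $j(\alpha)=\alpha_2+\dots+\alpha_c$. If $f$ is an $e$-sequence with ideal $J$ and zero scheme $W$, the monomials $f^\alpha$ give an isomorphism
\begin{equation}\label{eq:graded}
J^k/J^{k+1}\cong\bigoplus_{|\alpha|=k}\OO_W(-ke-j(\alpha)).
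\end{equation}
In particular $\OO/J^k\in\cM_r^\cm(X;U)$. Since $c\ge2$, the function $j(\alpha)$ takes every value from $0$ to $k$ on the multi-indices with $|\alpha|=k$. This is the only use of the hypothesis $c\ge2$.

Let $C_e$ be the constant family $\OO_X/J_0^N$, where $J_0$ is generated by an $e$-sequence on $X$ for the zero sheaf. These sequences form a connected variety, so $C_e$ is well defined up to $\sim$. Put
$$\sigma_e(M)=M(-Ne)\oplus C_e .$$
The same formula defines a bijection $\sigma_e\colon G_r(X;A)_P\to G_r(X;A)_{P'}$, where $P'$ depends only on $P$ and $e$.

Apply Lemma~\ref{l:seq}(2) to the zero sheaf over $U$. It shows that, if $e$ is large in terms of $U$, then every $e$-sequence over $U$ satisfies
\begin{equation}\label{eq:const}
\OO/J^N\sim C_e .
\end{equation}

\begin{construction}\label{con:thick}
An \emph{$e$-presentation} of $M\in\cE(U)$ is a pair $(f,\phi)$, where $f$ is an $e$-sequence for $M$ and
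$$\phi\colon\bigoplus_{|\alpha|=N}\OO(-j(\alpha))\to M$$
is a surjection. Since $JM=0$, the map $\phi$ and the isomorphism~\eqref{eq:graded} give a surjection $J^N\to M(-Ne)$. Its kernel is the ideal of a subscheme $Z(f,\phi)\subset X\times U$, and there is an exact sequence
$$0\to M(-Ne)\to\OO_{Z(f,\phi)}\to\OO/J^N\to0 .$$
Thus $\OO_{Z(f,\phi)}\in\cE(U)$, and we get a map $U\to\cH$. The construction commutes with base change. By Lemmas~\ref{l:seq} and~\ref{l:surj}, $e$-presentations exist for large $e$. By Lemma~\ref{l:ext} and~\eqref{eq:const}, for large $e$ they all satisfy
\begin{equation}\label{eq:sigma}
\OO_{Z(f,\phi)}\sim\sigma_e(M).
\end{equation}
\end{construction}

\begin{construction}\label{con:beta}
Let $U$ be a Jouanolou torsor over $\cH_P$, and let $M=\OO_\cZ$ be the structure sheaf of the universal subscheme over $U$. Take $e$ so large that Lemma~\ref{l:seq} applies to $M$ and~\eqref{eq:const} holds over $U$. Choose an $e$-sequence $f$ for $M$. Let $\phi_0$ be the canonical surjection $\OO\to\OO_\cZ$ on the summand $\alpha=(N,0,\dots,0)$, and zero on the other summands.

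The ideal of $Z(f,\phi_0)$ is generated by $f_1^NI_\cZ$, by the other monomials $f^\alpha$ with $|\alpha|=N$, and by $J^{N+1}$. The last of these is redundant, because $f_1\in I_\cZ$. So this ideal is exactly~\eqref{eq:link}. Composing with a continuous section of $U(\C)\to\cH_P$ gives the map
$$\beta_e\colon\cH_P\to\cH_{P'}.$$
By Lemma~\ref{l:seq}(2), its homotopy class does not depend on $f$. By~\eqref{eq:sigma}, every $Z\colon A\to\cH_P$ satisfies
\begin{equation}\label{eq:formula}
\OO_{\beta_eZ}\sim\sigma_e(\OO_Z)=\OO_Z(-2e^2)\oplus C_e .
\end{equation}
\end{construction}

The next lemma converts homotopies of sheaves into homotopies of subschemes.

\begin{lemma}\label{l:convert}
Let $Z,Z'\colon A\to\cH_P$ satisfy $\OO_Z\sim\OO_{Z'}$ in $\cE(A)$. Then $\beta_eZ\simeq\beta_eZ'$ for all large $e$.
\end{lemma}

\begin{proof}
Let $M$ be a family on a chart $A\to U(\C)$. For large $e$, any two $e$-presentations of $M$ are joined by a chain of $e$-presentations over $U\times\A^1$. Indeed, the conditions on $f$ and on $\phi$ are independent. So we may first change $f$ by Lemma~\ref{l:seq}(2), and then change $\phi$ by Lemma~\ref{l:surj}. Hence, for large $e$, Construction~\ref{con:thick} gives a well-defined class $\Phi_e(M)\in[A,\cH]$.

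Presentations can be pulled back. So refining the chart, or replacing $M$ by an isomorphic family, does not change $\Phi_e(M)$ once $e$ is large. If $M$ is a family on a chart of $A\times I$, an $e$-presentation of $M$ gives a homotopy between $\Phi_e(M|_{A\times0})$ and $\Phi_e(M|_{A\times1})$. The relation $\OO_Z\sim\OO_{Z'}$ involves finitely many such steps. Therefore $\Phi_e(\OO_Z)=\Phi_e(\OO_{Z'})$ for large $e$. Computing both sides on the chart of Construction~\ref{con:beta}, with the presentation $(f,\phi_0)$, gives $\beta_eZ\simeq\beta_eZ'$.
\end{proof}

The following lemma replaces the group completion.

\begin{lemma}\label{l:absorb}
Let $L\in\cE(A)$. For all large $e$ there is $L'\in\cE(A)$ with $C_e\sim L(-Ne)\oplus L'$.
\end{lemma}

\begin{proof}
Choose an $e$-sequence for $L$ on some chart, with ideal $J$. By~\eqref{eq:graded}, the sheaf $(J^{N-1}/J^N)(Ne)$ is a direct sum of sheaves $\OO_W(-j)$, in which $j$ takes every value from $-e$ to $e-1$. For large $e$, Lemma~\ref{l:surj} therefore gives a surjection $J^{N-1}/J^N\to L(-Ne)$. Its kernel $L''$ lies in $\cE$. By~\eqref{eq:const} and Lemma~\ref{l:ext},
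$$C_e\sim\OO/J^N\sim L(-Ne)\oplus L''\oplus\OO/J^{N-1}.\qedhere$$
\end{proof}

\begin{proposition}\label{p:two}
The following statements hold for all large $e$ and, once $e$ is chosen, for all large $e'$. The bounds depend on the given data.
\begin{enumerate}
\item If $Z,Z'\colon A\to\cH_P$ satisfy $[\OO_Z]=[\OO_{Z'}]$ in $G_r(X;A)$, then $\beta_{e'}\beta_eZ\simeq\beta_{e'}\beta_eZ'$.
\item If $\xi\in G_r(X;A)_P$, then $\sigma_{e'}\sigma_e\xi=[\OO_Z]$ for some map $Z\colon A\to\cH$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) There is $L\in\cE(A)$ with $\OO_Z\oplus L\sim\OO_{Z'}\oplus L$. For large $e$, take $L'$ as in Lemma~\ref{l:absorb}. By~\eqref{eq:formula},
$$\OO_{\beta_eZ}\sim(\OO_Z\oplus L)(-Ne)\oplus L'\sim(\OO_{Z'}\oplus L)(-Ne)\oplus L'\sim\OO_{\beta_eZ'}.$$
Now apply Lemma~\ref{l:convert} to $\beta_eZ$ and $\beta_eZ'$.

(2) Write $\xi=[M]-[L]$ with $M,L\in\cE(A)$. For large $e$, Lemma~\ref{l:absorb} shows that $\sigma_e\xi$ is the class of the family $M(-Ne)\oplus L'$. For large $e'$ this family has an $e'$-presentation. By~\eqref{eq:sigma}, the corresponding subscheme has class $\sigma_{e'}\sigma_e\xi$.
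\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lin}]
By~\eqref{eq:formula}, structure sheaves give a natural map
\begin{equation}\label{eq:colim}
[A,\cH_\infty]=\colim_j\,[A,\cH_{P_j}]\longrightarrow\colim_j G_r(X;A)_{P_j}\cong G_r(X;A)_{P_0}.
\end{equation}
The second colimit is taken along the bijections $\sigma_{e_j}$.

Let $A$ range over the countably many homotopy types of finite complexes. A \emph{task of stage $i$} is either a class in some $G_r(X;A)_{P_i}$, or a pair of elements of some $[A,\cH_{P_i}]$ with the same class in $G_r(X;A)$. There are countably many tasks of stage $i$, and they can be enumerated as soon as $e_0,\dots,e_{i-1}$ are chosen.

Fix an injection $\nu\colon\mathbb N\times\mathbb N\to\mathbb N$ with $\nu(i,l)\ge i$. When the construction reaches the index $j=2\nu(i,l)$, push the $l$-th task of stage $i$ forward to stage $j$. Proposition~\ref{p:two}, applied to the result, gives a lower bound for $e_j$ and then one for $e_{j+1}$. At every index impose also the bound required in Construction~\ref{con:beta}.

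Suppose that the sequence $(e_j)$ obeys all these bounds. By Proposition~\ref{p:two}(1), any two maps with the same class become homotopic at a later stage. By Proposition~\ref{p:two}(2), every class is represented by a family of subschemes at a later stage. Hence~\eqref{eq:colim} is bijective for every $A$.
\end{proof}

\begin{thebibliography}{BEHKSY}

\bibitem[AGMMR]{AGMMR} A.~Aumonier, M.~Graffeo, S.~Monavari, R.~Moschetti, A.~T.~Ricolfi, \emph{Motivic and cohomological stabilisation of the Quot scheme of points}, arXiv:2601.20804.

\bibitem[BEHKSY]{BEHKSY} T.~Bachmann, E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo, M.~Yakerson, \emph{On the infinite loop spaces of algebraic cobordism and the motivic sphere}, \'Epijournal G\'eom. Alg\'ebrique 5 (2021).

\bibitem[F]{F} E.~M.~Friedlander, \emph{Algebraic cycles, Chow varieties, and Lawson homology}, Compositio Math. 77 (1991), 55--93.

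\bibitem[FW]{FW} E.~M.~Friedlander, M.~E.~Walker, \emph{Comparing $K$-theories for complex varieties}, Amer. J. Math. 123 (2001), 779--810.

\bibitem[GNP]{GNP} G.~Garkusha, A.~Neshitov, I.~Panin, \emph{Framed motives of relative motivic spheres}, Trans. Amer. Math. Soc. 374 (2021); arXiv:1604.02732.

\bibitem[Go]{Go} G.~Gotzmann, \emph{Computation of the first Chow group of a Hilbert scheme of space curves}, arXiv preprint.

\bibitem[Gr]{Gr} D.~R.~Grayson, \emph{Weight filtrations via commuting automorphisms}, $K$-Theory 9 (1995), 139--172.

\bibitem[H1]{H1} R.~Hartshorne, \emph{Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES 29 (1966), 5--48.

\bibitem[H2]{H2} R.~Hartshorne, \emph{On the connectedness of the Hilbert scheme of curves in $\PP^3$}, Comm. Algebra 28 (2000), 6059--6077.

\bibitem[HMP]{HMP} R.~Hartshorne, M.~Martin-Deschamps, D.~Perrin, \emph{Triades et familles de courbes gauches}, Math. Ann. 315 (1999), 397--468.

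\bibitem[Ho]{Ho} G.~Horrocks, \emph{Fixed point schemes of additive group actions}, Topology 8 (1969), 233--242.

\bibitem[HJNTY]{HJNTY} M.~Hoyois, J.~Jelisiejew, D.~Nardin, B.~Totaro, M.~Yakerson, \emph{The Hilbert scheme of infinite affine space and algebraic $K$-theory}, arXiv:2002.11439.

\bibitem[J]{J} J.-P.~Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341, Springer, 1973, 293--316.

\bibitem[KMMNP]{KMMNP} J.~O.~Kleppe, J.~C.~Migliore, R.~Mir\'o-Roig, U.~Nagel, C.~Peterson, \emph{Gorenstein liaison, complete intersection liaison invariants and unobstructedness}, Mem. Amer. Math. Soc. 154 (2001).

\bibitem[L]{L} H.~B.~Lawson, \emph{Algebraic cycles and homotopy theory}, Ann. of Math. 129 (1989), 253--291.

\bibitem[LR]{LR} R.~Lazarsfeld, P.~Rao, \emph{Linkage of general curves of large degree}, Lecture Notes in Math. 997, Springer, 1983, 267--289.

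\bibitem[S]{S} G.~Segal, \emph{$K$-homology theory and algebraic $K$-theory}, Lecture Notes in Math. 575, Springer, 1977, 113--127.

\bibitem[W]{W} M.~E.~Walker, \emph{Semi-topological $K$-homology and Thomason's theorem}, $K$-Theory 26 (2002), 207--286.

\bibitem[We]{We} C.~A.~Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
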